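\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{Blow-up below the line soliton and bounds on global solutions for wave guide Schr\"odinger and half-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the focusing wave guide Schr\"odinger equation on $\R\times\T$ forms singularities in finite time for the energy-subcritical powers $17/5<p<5$. Negative energy is not sufficient on the cylinder, because of the line solitons. For data of finite variance in the unbounded direction, we show that blow-up occurs whenever the energy is below a threshold depending only on the mass, and that every global solution has bounded time-averaged energy norm. For small mass we find the exact threshold: the line soliton is the unique global solution of least energy. The same proof shows that, for the one-dimensional half-wave equation with $p>7$, every nonzero solution of nonpositive energy blows up, with no assumption of symmetry or decay. The main tool is a sharp finite speed of propagation for a Riesz potential of the mass density.
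\end{abstract}

\section{Introduction}
This paper concerns singularity formation for the wave guide Schr\"odinger equation
\begin{equation}\label{WS}
i\partial_t\psi+\partial_{xx}\psi-|D_y|\psi+|\psi|^{p-1}\psi=0,\qquad (x,y)\in\R\times\T .
\end{equation}
Here $1<p<5$, $\T=\R/2\pi\Z$, and $|D_y|$ multiplies the $n$th Fourier mode in $y$ by $|n|$. The flow conserves the mass and the energy,
\[
\cM(u)=\|u\|_{L^2}^2,\qquad \cH(u)=\frac12\cK(u)-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1},
\]
where $\cK(u)=\|\partial_xu\|_{L^2}^2+\||D_y|^{1/2}u\|_{L^2}^2$. We write $X^s=H^1_xL^2_y\cap L^2_xH^s_y$. The energy space is $X=X^{1/2}$, with $\|u\|_X^2=\cK(u)+\cM(u)$.

The model goes back to Xu \cite{Xu}, who described small solutions of the defocusing cubic equation. On the plane, Bahri, Ibrahim and Kikuchi \cite{BIK1} solved the Cauchy problem locally for $s>1/2$, and Chen \cite{Chen} proved global well-posedness for $p\le2$. Rough data are treated in \cite{Kato,CGI}.

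On the cylinder, the basic special solutions are the line solitons $e^{i\omega t}R_\omega(x)$, $\omega>0$, where $R_\omega$ is the positive even decaying solution of $-R''+\omega R=R^p$. Bahri, Ibrahim and Kikuchi \cite{BIK2} located their threshold of transverse instability at $\omega_p=4/((p-1)(p+3))$, and proved that they are the ground states for small $\omega$. By scaling,
\begin{equation}\label{line}
\cM(R_\omega)=c\,\omega^{\nu},\qquad \cH(R_\omega)=-c'\cM(R_\omega)^{1+1/\nu},\qquad \nu=\frac{5-p}{2(p-1)},
\end{equation}
with $c,c'>0$. So \eqref{WS} has global solutions of arbitrarily negative energy. On the other hand, for $p>7/3$ the energy is unbounded below at each fixed mass, and one expects solutions that concentrate in both variables to collapse. To our knowledge, no blow-up solution of \eqref{WS} was known for any $p<5$.

The difficulty lies in the variable $y$, and is already present in the half-wave equation
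\begin{equation}\label{HW}
i\partial_t\psi-|D_y|\psi+|\psi|^{p-1}\psi=0,\qquad y\in\R\ \text{ or }\ y\in\T .
\end{equation}
The known results can be grouped as follows.
\begin{itemize}
\item Glassey's argument \cite{Glassey}, applied in $x$ alone as in Martel \cite{Martel}, gives blow-up for \eqref{WS} only if $p\ge5$.
\item The localized virial method of Ogawa and Tsutsumi \cite{OT} was extended to $(-\Delta)^s$ by Boulenger, Himmelsbach and Lenzmann \cite{BHL}, and to the mass-critical power by Nguyen and Dinh \cite{ND}. On the whole space these results need radial data, dimension at least two and $s>1/2$.
\item For \eqref{HW} on $\R$ with the mass-critical power $p=3$, blow-up is known near the ground state. See Krieger, Lenzmann and Rapha\"el \cite{KLR}, and, for even data of negative energy, Park \cite{Park} and Kim, Kwon and Park \cite{KKP}.
\item For the classical Schr\"odinger equation, Yang \cite{Yang} removed the symmetry and variance assumptions by adapting the virial weight to the mass distribution. See \cite{gen} for critical regularities $0<s_c\le1/2$.
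\end{itemize}

We work with the following notion of solution. For \eqref{HW} the variable $x$ is dropped from all definitions, so that $X^s=H^s$.

\begin{definition}\label{def}
A solution on an interval $I\ni0$ is a function $\psi\in C(I;X)\cap L^{p-1}_{\rm loc}(I;L^\infty)$ that satisfies the Duhamel formula. We say that blow-up occurs for $\psi_0\in X$ if there is no solution with $\psi(0)=\psi_0$ on $[0,\infty)$, and none on $(-\infty,0]$.
\end{definition}

If $\psi_0\in X^s$ with $1/2<s\le1$, there is a unique maximal solution in $X^s$ (Lemma \ref{local}). Blow-up then implies that its lifespan is a bounded interval and that $\|\psi(t)\|_{X^s}\to\infty$ at both ends.

Our main result holds for every value of the mass.

\begin{theorem}\label{thm1}
Let $17/5<p<5$. There exist $C_*,C,\gamma>0$, depending only on $p$, with the following properties. Put $\Lambda(M)=C_*(M+M^{1+\gamma})$, and let $\psi_0\in X$ satisfy $x\psi_0\in L^2$ and $\cM(\psi_0)=M$.
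\begin{itemize}
\item[(i)] If $\cH(\psi_0)<-\Lambda(M)$, then blow-up occurs for \eqref{WS}.
\item[(ii)] Whatever its energy, a solution of \eqref{WS} on $[0,\infty)$ with initial value $\psi_0$ satisfies
\begin{equation}\label{avg}
\limsup_{T\to\infty}\frac1T\int_0^T\cK(\psi(t))\,dt\le C\big(\cH(\psi_0)+\Lambda(M)\big).
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Part (i) applies to smooth compactly supported data of any prescribed mass. Indeed, for $0\ne\phi\in C_c^\infty(\R^2)$ and large $\lambda$, the function $\lambda^{3/4}\phi(\lambda^{1/2}x,\lambda y)$ lives on $\R\times\T$, its mass does not depend on $\lambda$, and its energy tends to $-\infty$. By \eqref{line}, no threshold growing more slowly than $M^{1+1/\nu}$ is possible.
\end{remark}

For small mass we determine the threshold exactly. This characterizes the line soliton among all global solutions, whereas \cite{BIK2} characterizes it among standing waves.

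\begin{theorem}\label{thm2}
Let $17/5<p<5$. There exist $\omega_0,c_0,c_1>0$ such that the following holds for $0<\omega\le\omega_0$ and $M=\cM(R_\omega)$. Let $\psi_0\in X$ satisfy $x\psi_0\in L^2$ and $\cM(\psi_0)=M$, and put $Z_*=c_1M^{-\nu/(1-\nu)}$.
\begin{itemize}
\item[(i)] Suppose $\cH(\psi_0)\le c_0Z_*$. If $\|\psi_0\|_X^2\le Z_*$, then $\|\psi(t)\|_X^2\le8\cH(\psi_0)+2M$ as long as the solution exists. If $\|\psi_0\|_X^2>Z_*$, then blow-up occurs.
\item[(ii)] Suppose $\cH(\psi_0)\le\cH(R_\omega)$. Then either $\psi_0=e^{i\vartheta}R_\omega(\cdot-x_0)$ for some $\vartheta,x_0\in\R$, or blow-up occurs.
\end{itemize}
\end{theorem}

No decay in $y$ is used in the proof. For the half-wave equation we therefore obtain a result with no condition on the data other than their energy.

\begin{theorem}\label{thm3}
Let $p>7$.
\begin{itemize}
\item[(i)] For \eqref{HW} on $\R$, blow-up occurs for every $\psi_0\neq0$ with $\cH(\psi_0)\le0$. Every solution on $[0,\infty)$ satisfies \eqref{avg} with $\Lambda$ replaced by $0$.
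\item[(ii)] For \eqref{HW} on $\T$ or $\R$, both conclusions of Theorem \ref{thm1} hold.
\end{itemize}
\end{theorem}

For these powers, well-posedness in $X$ is open. One may therefore ask whether the solutions above merely leave the class of Definition \ref{def} and go on with bounded energy norm. The last result excludes this for the natural regularization. Let $\psi_k\in C(\R;X)$ be the solution with initial value $\psi_0$ when the nonlinearity is replaced by the Lipschitz function $f_k(\psi)=\min(|\psi|,k)^{p-1}\psi$.

\begin{theorem}\label{thm4}
In the setting of Theorem \ref{thm1} or Theorem \ref{thm3} (ii), let $\cH(\psi_0)<-\Lambda(M)$. Then there is $T<\infty$ such that $\sup_{0\le t\le T}\|\psi_k(t)\|_X\to\infty$ as $k\to\infty$.
\end{theorem}

\begin{remark}
We do not reach the powers $7/3\le p\le17/5$ for \eqref{WS}, which include the cubic one, nor $3\le p\le7$ for \eqref{HW}. We do not prove that the $X$ norm of the unregularized solution diverges at the blow-up time. For large mass our threshold is not claimed to be sharp, and we do not decide whether arbitrarily small perturbations in $X$ of an unstable line soliton blow up.
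\end{remark}

Let us describe the proof. Write $K_x$ and $K_y$ for the two parts of $\cK$, $P=\|\psi\|_{L^{p+1}}^{p+1}$ and $\theta=(p-1)/(p+1)$. Formally,
\[
\frac{d}{dt}\Im\int y\,\overline\psi\,\partial_y\psi=K_y-\theta P .
\]
This quantity is not defined on $\T$, and on $\R$ it is not the derivative of a positive variance. We replace $y$ by a small weight $b(t,y)$ that has slope one wherever the potential energy is concentrated. If that set moves at speed $v$, the term containing $\partial_tb$ costs $vK_y$. Unlike for the Schr\"odinger equation, there is no Galilean structure to give this term a sign, so we must bound $v$.

The mass density $\rho=\int|\psi|^2dx$ has no finite speed of propagation. The key observation is that its Riesz potential $|y|^{\alpha-1}*\rho$ does, and that the speed is $v=1/\sin(\pi\alpha/2)$. A concentration of width $\ell$ has density $\ell^{-\nu}$, so the potential detects it when $\alpha<\nu$. An inf-convolution of the primitive of the potential then yields the weight. In time average and up to errors, we obtain $K_y\ge\theta P/(1+v)$, while the variance in $x$ gives $K_x\ge\theta P/2$. These two bounds are incompatible with very negative energy if $(1+v)\nu<1$. Such a choice of $\alpha$ is possible exactly when $\nu<1/3$.

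Several ingredients have antecedents. Virial weights built from the mass appear in the interaction identities of Planchon and Vega \cite{PV} and, for blow-up, in \cite{Yang,gen}. Our weight was suggested by the Lipschitz functions that Alberti, Cs\"ornyei and Preiss \cite{ACP} attach to sets of small width along curves. The final integration in time is the test function method \cite{MP}; compare also the weighted bounds of \cite{MRS}.

Section 2 proves the propagation estimate, and Section 3 the virial inequality. Theorems \ref{thm1}, \ref{thm3} and \ref{thm4} are proved in Section 4, and Theorem \ref{thm2} in Section 5. The appendix collects the local theory.

\subsection{Notation}
\noindent\textbullet~We treat both equations at once, with $(x,y)\in\R^d\times Y$. For \eqref{WS}, $d=1$ and $Y=\T$. For \eqref{HW}, $d=0$, $Y\in\{\R,\T\}$, and integrals and derivatives in $x$ are omitted. Functions on $\T$ are identified with periodic functions on $\R$.

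\noindent\textbullet~We put $\nu=\frac2{p-1}-\frac d2$, in agreement with \eqref{line}. The hypothesis on $p$ in all four theorems is $0<\nu<1/3$. By concavity, $\sin(\pi\nu/2)\ge3\nu/2$, so $\nu+\nu/\sin(\pi\nu/2)\le\nu+\frac23<1$. We can therefore fix $\alpha\in(0,\nu)$ such that
\begin{equation}\label{alpha}
(1+v)\nu<1,\qquad v:=\frac1{\sin(\pi\alpha/2)},
\end{equation}
and we set $\gamma=1/(\nu-\alpha)$.

\noindent\textbullet~Given a nonzero solution, $M$ and $H$ are its mass and energy. We write $K=K_x+K_y=\cK(\psi(t))$, $Z=K+M$ and $f(\psi)=|\psi|^{p-1}\psi$. The quantities $P$, $\theta$ and $\rho$ are as above.

\noindent\textbullet~$\langle u,w\rangle=\Re\int u\overline w\,dxdy$, extended by duality. Constants $C$ depend only on $d$, $p$ and the fixed cutoffs. Constants $C_\eps$ may also depend on $\eps$.

\section{Propagation of the mass}
For a real function $\chi$ on $Y$, put $\cC_\chi(u)=2\Im\int_Y\chi\,\overline u\,|D_y|u\,dy$. This is the quadratic form of the Calder\'on commutator $i[|D_y|,\chi]$, and it governs the flux of mass. Let $\kappa_\R(z)=1/(\pi z^2)$ and $\kappa_\T(z)=1/(4\pi\sin^2(z/2))$. Symmetrizing the singular integral formula for $|D_y|$ gives
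\begin{equation}\label{kernel}
\cC_\chi(u)=-\iint_{Y\times Y}\kappa_Y(y-y')\big(\chi(y)-\chi(y')\big)\Im\big(\overline{u(y)}u(y')\big)\,dydy' .
\end{equation}
The integral converges absolutely when $\chi$ is H\"older continuous and $u\in C_c^\infty(Y)$.

\begin{lemma}\label{sharp}
Let $\chi_\alpha(y)=\alpha^{-1}\operatorname{sgn}(y)|y|^\alpha$. For all $u\in C_c^\infty(\R)$,
\[
|\cC_{\chi_\alpha}(u)|\le v\int_\R|y|^{\alpha-1}|u|^2dy ,
\]
and the constant $v$ cannot be lowered.
\end{lemma}

\begin{proof}
Write $u(\pm e^s)=e^{-\alpha s/2}g_\pm(s)$, so that the weighted integral equals $\|g_+\|_{L^2}^2+\|g_-\|_{L^2}^2$. In these variables, \eqref{kernel} is the quadratic form of convolution with the matrix
\[
\frac{i}{\pi\alpha}\begin{pmatrix}A&B\\-B&-A\end{pmatrix},\qquad
A(s)=\frac{\sinh(\alpha s/2)}{2\sinh^2(s/2)},\quad B(s)=\frac{\cosh(\alpha s/2)}{2\cosh^2(s/2)} .
\]
The kernel $A$ is taken as a principal value. This is legitimate because \eqref{kernel} converges absolutely and the Fourier transforms of the truncations of $A$ converge boundedly.

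For $|\Re\beta|<1$ we have the classical formulas
\[
\int_\R\frac{\cosh\beta s}{4\cosh^2(s/2)}\,ds=\frac{\pi\beta}{\sin\pi\beta},\qquad
\int_\R\frac{\cosh\beta s-1}{4\sinh^2(s/2)}\,ds=1-\pi\beta\cot\pi\beta .
\]
Take $\beta=\alpha/2+i\xi$, and write $w=\pi\beta=a+i\tau$ with $a=\pi\alpha/2$. Then
\[
A_\xi:=\int A(s)\sin\xi s\,ds=-2\Im(w\cot w),\qquad
B_\xi:=\int B(s)\cos\xi s\,ds=2\Re\frac{w}{\sin w}.
\]
The symbol of the convolution is the Hermitian matrix
\[
\frac1{2a}\begin{pmatrix}A_\xi&iB_\xi\\-iB_\xi&-A_\xi\end{pmatrix},
\]
whose norm is $(A_\xi^2+B_\xi^2)^{1/2}/(2a)$. With $\Delta=\sin^2a+\sinh^2\tau$,
\begin{align*}
\Delta\,\Im(w\cot w)&=\tau\sin a\cos a-a\sinh\tau\cosh\tau,\\
\Delta\,\Re(w/\sin w)&=a\sin a\cosh\tau+\tau\cos a\sinh\tau .
\end{align*}
The cross terms cancel in the sum of squares, so the squared norm is
\[
\frac{a^2\cosh^2\tau+\tau^2\cos^2a}{a^2(\sin^2a+\sinh^2\tau)} .
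\]
This is at most $1/\sin^2a=v^2$ if and only if $\tau^2\sin^2a\cos^2a\le a^2\sinh^2\tau\cos^2a$. The last inequality is true, with equality at $\tau=0$. Plancherel's theorem gives both assertions.
\end{proof}

From now on $\chi$ is a fixed odd function on $Y$ that is supported in $[-2,2]$, equals $\chi_\alpha$ on $[-1,1]$, and is smooth away from $0$.

\begin{lemma}\label{trunc}
For $u\in C_c^\infty(Y)$ we have $|\cC_\chi(u)|\le v\int_Y\chi'|u|^2dy+C\|u\|_{L^2}^2$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty((-1,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. Split $\chi=\chi_1+\chi_2$, where $\chi_1$ is supported in $[-\frac14,\frac14]$ and $\chi_2$ is smooth. The form $\cC_{\chi_2}$ is bounded on $L^2$, because $||\xi|-|\xi'||\le|\xi-\xi'|$. The difference $\cC_{\chi_1}(u)-\cC_{\chi_1}(\zeta u)$ has the kernel
\[
\big(1-\zeta(y)\zeta(y')\big)\kappa_Y(y-y')\big(\chi_1(y)-\chi_1(y')\big).
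\]
It vanishes for $|y-y'|<1/4$ and is square integrable. Hence $|\cC_\chi(u)-\cC_\chi(\zeta u)|\le C\|u\|_{L^2}^2$.

Only the points $|y|,|y'|<1$ contribute to $\cC_\chi(\zeta u)$. There $\chi=\chi_\alpha$, and $\kappa_Y-\kappa_\R$ is bounded. So Lemma \ref{sharp} applies to $\zeta u$, up to another error $C\|u\|_{L^2}^2$. Finally, $|y|^{\alpha-1}\zeta^2\le\chi'+C$.
\end{proof}

Let $\psi$ be a nonzero solution on $[0,T]$, and define
\[
\Phi(t,y)=\int_Y\chi(y-y')\rho(t,y')\,dy',\qquad I(t,y)=\int_{|z|\le1}|z|^{\alpha-1}\rho(t,y-z)\,dz .
\]
By the Sobolev embedding, $\rho(t)\in L^q(Y)$ for all $1\le q<\infty$. Since $\chi'\in L^{q}$ for some $q>1$, the function $\Phi(t,\cdot)$ is of class $C^1$.

\begin{proposition}\label{speed}
There is a constant $C_0$ such that $|\Phi|\le C_0M$, $\partial_y\Phi\ge I-C_0M$, and
\begin{equation}\label{cone}
\Phi\big(t',y+v|t'-t|\big)\ge\Phi(t,y)-C_0M|t'-t|\qquad(t,t'\in[0,T]).
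\end{equation}
\end{proposition}

\begin{proof}
The first two bounds follow from the definition of $\chi$. Let $\tilde\chi$ be the convolution of $\chi$ with an even nonnegative mollifier, and let $\tilde\Phi=\tilde\chi*\rho$. Averaging over translations, we see that Lemma \ref{trunc} holds for $\tilde\chi$ with the same constants. It extends to all $u\in L^2(Y)$ by density. Lemma \ref{local} gives
\[
\partial_t\tilde\Phi(t,y)=-\int\cC_{\tilde\chi(\cdot-y)}\big(\psi(t,x,\cdot)\big)\,dx ,
\]
and so $|\partial_t\tilde\Phi|\le v\,\partial_y\tilde\Phi+CM$. Integrate this along the lines $h\mapsto(t\pm h,y+vh)$, and let $\tilde\chi\to\chi$ uniformly.
\end{proof}

\section{Virial inequality}
Throughout this section, $\psi$ is a nonzero solution on $[0,T]$ and $0<\eps<1$.

\subsection{Construction of the weight}
Put
\[
\eta(t)=\eps\min(1,T-t),\qquad \phi(t,y)=\frac{\eta(t)}{C_0M}\Phi(t,y),
\]
and define
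\begin{equation}\label{weight}
b(t,y)=\inf_{z\ge0}\big\{\phi(t,y-z)+z\big\},\qquad \Omega_t=\{y\colon\partial_y\phi(t,y)>1\}.
\end{equation}
The set $\Omega_t$ is open. Its complement is nonempty because $\phi$ is bounded. When $Y=\T$, the function $b$ is periodic.

\begin{lemma}\label{lem-b}
The function $b$ is Lipschitz on $[0,T]\times Y$, and
\[
|b|\le\eta,\qquad -\eps\le\partial_yb\le1,\qquad |\partial_tb|\le v+2\eps .
\]
Moreover $\partial_yb(t,\cdot)=1$ on $\Omega_t$. If $t<T$ and $y\notin\Omega_t$, then $I(t,y)\le2C_0M/\eta(t)$.
\end{lemma}

\begin{proof}
Proposition \ref{speed} and $|\eta'|\le\eps$ give $|\phi|\le\eta$, $\partial_y\phi\ge-\eps$, and
\[
\phi\big(t',y+v|t'-t|\big)\ge\phi(t,y)-2\eps|t'-t| .
\]
The infimum in \eqref{weight} preserves each of these three properties. Next,
\[
b(t,y)-y=\inf_{y'\le y}\{\phi(t,y')-y'\}.
\]
The right side is nonincreasing in $y$, so $\partial_yb\le1$. It is constant on any interval where $\phi(t,y)-y$ increases, so $\partial_yb=1$ on $\Omega_t$. We now have
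\[
b(t',y)\ge b\big(t',y+v|t'-t|\big)-v|t'-t|\ge b(t,y)-(v+2\eps)|t'-t| ,
\]
and we may exchange $t$ and $t'$. The last assertion follows from $I\le\partial_y\Phi+C_0M$.
\end{proof}

The weight is only Lipschitz, and we cannot afford to lose constants. For this reason we keep only the diagonal part of the virial in a narrow frequency decomposition.

Let $N_j=(1+\eps)^{j/3}$. Choose a real $m\in C_c^\infty((1,1+\eps))$ with $\sum_{j\in\Z}m(\xi/N_j)^2=1$ for $\xi>0$. In what follows $N$ ranges over $\{N_j\colon j\ge0\}$. With $D_y=-i\partial_y$, set
\[
\Pi_N^\pm=m(\pm D_y/N),\qquad m_0(\xi)=1-\sum_Nm(|\xi|/N)^2\in C_c^\infty(\R).
\]
For $g=\Pi_N^\pm\psi$ we have $\|g\|_{L^2}\|\partial_yg\|_{L^2}\le(1+\eps)\||D_y|^{1/2}g\|_{L^2}^2$. Hence
\begin{equation}\label{narrow}
\sum_{N,\pm}\|\Pi_N^\pm\psi\|_{L^2}\|\partial_y\Pi_N^\pm\psi\|_{L^2}\le(1+\eps)K_y .
\end{equation}
Our functional is
\begin{equation}\label{B}
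\cB(t)=\sum_{N,\pm}\Im\int b(t,y)\,\overline{\Pi_N^\pm\psi}\;\partial_y\Pi_N^\pm\psi\,dxdy .
\end{equation}
By \eqref{narrow}, $|\cB(t)|\le2\eta(t)K(t)$.

\subsection{The nonlinear term}
Fix $t<T$. Let $\delta(y)=\operatorname{dist}(y,Y\setminus\Omega_t)$, and define $\Theta>0$ by
\begin{equation}\label{Theta}
\Theta^{p+1}=Z\Big[\frac M\eta\Big(\frac MZ\Big)^{\nu-\alpha}\Big]^{\frac{p-1}2}.
\end{equation}
The next lemma says that $\psi$ is subcritical at every scale that reaches outside $\Omega_t$.

\begin{lemma}\label{outside}
Let $h\in C_c^\infty(\R)$. Then $\|h(D_y)\psi\|_{L^{p+1}}\le C_h\Theta$. If $h$ vanishes near $0$, then
\[
\sum_N\Big\|\frac{h(D_y/N)\psi}{1+N\delta}\Big\|_{L^{p+1}}\le C_{h,\eps}\Theta .
\]
\end{lemma}

\begin{proof}
Let $a=d(p-1)/2<2$, so that $2-a=(p-1)\nu$. Let $0\le w(y)\le1$. The Gagliardo--Nirenberg inequality in $x$ and H\"older's inequality in $y$ give
\begin{equation}\label{GN}
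\|wg\|_{L^{p+1}}^{p+1}\le C\sup_y\big(w(y)\|g(\cdot,y)\|_{L^2_x}\big)^{p-1}\|g\|_{L^2}^{(p-1)\nu}\|\partial_xg\|_{L^2}^{a}.
\end{equation}
For $d=0$ the last factor is absent and the inequality is trivial.

For $g=h(D_y)\psi$ and $w=1$, we have $\sup_y\|g(\cdot,y)\|_{L^2_x}^2\le C_hM$. The right side of \eqref{GN} is then at most $C_hZ[M(M/Z)^\nu]^{(p-1)/2}\le C_h\Theta^{p+1}$.

Now let $g=h(D_y/N)\psi$ and $w=(1+N\delta)^{-1}$. Given $y$, choose $y_0\notin\Omega_t$ with $|y-y_0|=\delta(y)$. The kernel of $h(D_y/N)$ is bounded by $C_hN(1+N|z|)^{-2}$. By the Cauchy--Schwarz inequality,
\begin{align*}
\|g(\cdot,y)\|_{L^2_x}^2&\le C_h\int_\R\frac{N\rho(y-z)}{(1+N|z|)^2}\,dz\\
&\le C_h(1+N\delta(y))^2\int_\R\frac{N\rho(y_0-z)}{(1+N|z|)^2}\,dz .
\end{align*}
We have $N(1+N|z|)^{-2}\le\min(N^\alpha|z|^{\alpha-1},z^{-2})$. So the last integral is at most $N^\alpha I(t,y_0)+CM$, which is at most $CN^\alpha M/\eta$ by Lemma \ref{lem-b}.

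Since $h$ vanishes near $0$, we also have $\|g\|_{L^2}^2\le C_h\min(M,Z/N)$. Thus \eqref{GN} yields
\[
\|wg\|_{L^{p+1}}^{p+1}\le C_hZ\Big[\frac M\eta N^\alpha\min\Big(\frac MZ,\frac1N\Big)^\nu\Big]^{\frac{p-1}2}.
\]
Because $0<\alpha<\nu$, the right side decays geometrically as $N$ moves away from $Z/M\ge1$. At $N=Z/M$ it equals $C_h\Theta^{p+1}$. Taking roots and summing proves the lemma.
\end{proof}

Write $b'=\partial_yb$ and $L=b\partial_y+\frac12b'$. Since $b$ is bounded and Lipschitz, $L$ maps $L^2_xH^{1/2}_y$ to $L^2_xH^{-1/2}_y$.

\begin{lemma}\label{nonlinear}
If $\psi(t)\in X\cap L^\infty$, then
\[
-2\sum_{N,\pm}\big\langle\Pi_N^\pm f(\psi),L\Pi_N^\pm\psi\big\rangle\le-\theta P+C_\eps P^{\frac p{p+1}}\Theta .
\]
\end{lemma}

\begin{proof}
Let $\Pi=\Pi_N^\pm$ have symbol $\mu$ and convolution kernel $k$ on $\R$, and let $g=\Pi\psi$. Then
\[
[\Pi,L]g(y)=\int_\R k(z)\Big\{\big(b(y-z)-b(y)\big)\partial_yg(y-z)+\tfrac12\big(b'(y-z)-b'(y)\big)g(y-z)\Big\}dz .
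\]
Insert $b(y-z)-b(y)=-z+\int_{y-z}^y(1-b')$. The term $-z$ produces the multiplier $\xi\mu'(\xi)$ applied to $g$. We call the rest $\mathcal R_N^\pm$.

The two coefficients in $\mathcal R_N^\pm$ are bounded by $2|z|$ and $1$. They vanish when the segment from $y-z$ to $y$ lies in $\Omega_t$, and in particular when $\delta(y-z)>|z|$. Since $|k(z)|\le C_\eps N(1+N|z|)^{-4}$, we obtain
\[
|\mathcal R_N^\pm(x,y)|\le C_\eps\int_\R\frac{N}{(1+N|z|)^2}\Big(\frac{|g|+N^{-1}|\partial_yg|}{1+N\delta}\Big)(x,y-z)\,dz .
\]
Minkowski's inequality and Lemma \ref{outside} give
\begin{equation}\label{R}
\sum_{N,\pm}\|\mathcal R_N^\pm\|_{L^{p+1}}\le C_\eps\Theta .
\end{equation}

Now sum over $N<N_J$. The sum of the symbols $\mu^2$ is $m_0(\xi/N_J)-m_0(\xi)$. Hence the sum of $\xi\mu'\mu$ is $m_1(\xi/N_J)-m_1(\xi)$, where $m_1=\frac12\xi m_0'$. Therefore
\begin{align*}
\sum_{N<N_J,\pm}\Pi_N^\pm L\Pi_N^\pm\psi={}&Lm_0(D_y/N_J)\psi+m_1(D_y/N_J)\psi\\
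&-Lm_0(D_y)\psi-m_1(D_y)\psi+\sum_{N<N_J,\pm}\mathcal R_N^\pm .
\end{align*}
Pair this identity with $f(\psi)\in X$ and let $J\to\infty$. We have $m_0(D_y/N_J)\psi\to\psi$ in $X$ and $m_1(D_y/N_J)\psi\to0$ in $L^2$. By Lemma \ref{outside} and \eqref{R}, the second line has $L^{p+1}$ norm at most $C_\eps\Theta$. Thus the left side of the lemma is at most
\[
-2\langle f(\psi),L\psi\rangle+C_\eps P^{\frac p{p+1}}\Theta .
\]

Integration by parts gives
\begin{equation}\label{pressure}
-2\langle f(\psi),L\psi\rangle=-\theta\int b'|\psi|^{p+1}\le-\theta P+2\|1_{Y\setminus\Omega_t}\psi\|_{L^{p+1}}^{p+1}.
\end{equation}
To justify it, mollify $\psi$ in $y$. The mollified functions converge strongly in $X$, and their images under $f$ converge weakly in $X$.

Finally, $\psi=m_0(D_y)\psi+\sum(\Pi_N^\pm)^2\psi$, and $\delta=0$ outside $\Omega_t$. So Lemma \ref{outside} gives $\|1_{Y\setminus\Omega_t}\psi\|_{L^{p+1}}\le C_\eps\Theta$. The last term in \eqref{pressure} is then at most $C_\eps P^{p/(p+1)}\Theta$.
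\end{proof}

\subsection{The differential inequality}

\begin{proposition}\label{virial}
The function $\cB$ is absolutely continuous on $[0,T]$. For almost every $t$,
\[
\cB'\le(1+v)K_y-\theta P+C_1\eps(K+P)+\mathcal E(t),
\]
where $C_1=v+6$ and $\mathcal E(t)=M+C_\eps M^{1+\gamma}\min(1,T-t)^{-\gamma}$.
\end{proposition}

\begin{proof}
The function $g=\Pi_N^\pm\psi$ solves
\[
\partial_tg=i\partial_{xx}g\mp\partial_yg+i\Pi_N^\pm f(\psi).
\]
As $b$ does not depend on $x$, replacing $g$ by $e^{-it\partial_{xx}}g$ does not change its contribution to \eqref{B}. The new function is absolutely continuous in time with values in $L^2_xH^2_y$. We may therefore differentiate, and we find
\[
\frac d{dt}\Im\int b\,\overline g\,\partial_yg=\Im\int(\partial_tb\pm\partial_yb)\,\overline g\,\partial_yg-2\big\langle\Pi_N^\pm f(\psi),Lg\big\rangle .
\]
The sum over $(N,\pm)$ of the absolute values of the right side is at most $C_\eps(\|\psi\|_X^2+\|f(\psi)\|_X\|\psi\|_X)$. This is integrable in time, so the series \eqref{B} can be differentiated term by term. Lemma \ref{lem-b}, \eqref{narrow} and Lemma \ref{nonlinear} give
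\[
\cB'\le(1+\eps)(1+v+2\eps)K_y-\theta P+C_\eps P^{\frac p{p+1}}\Theta .
\]
Put $\beta=(\nu-\alpha)(p-1)/2\in(0,1)$. Then $\Theta^{p+1}=Z^{1-\beta}\big(M(M/\eta)^\gamma\big)^\beta$. Two applications of Young's inequality bound the last term by $\eps P+\eps Z+C_\eps M(M/\eta)^\gamma$.
\end{proof}

\section{Blow-up and bounds on global solutions}
\subsection{An a priori estimate}
Fix an integer $n\ge2$ with $n>\gamma$.

\begin{proposition}\label{apriori}
There are $c_2,c_3,C_*>0$, depending only on $d$ and $p$, with the following property. Let $\psi$ be a solution on $[0,T]$, with $x\psi_0\in L^2$ if $d=1$. Then, with $\Lambda(M)=C_*(M+M^{1+\gamma})$,
\begin{equation}\label{main}
c_2\int_0^T(T-t)^nK(t)\,dt\le c_3\big(H+\Lambda(M)\big)T^{n+1}+C(\psi_0)(1+T^n).
\end{equation}
The constant $C(\psi_0)$ does not depend on $T$.
\end{proposition}

\begin{proof}
We may assume $\psi_0\ne0$. Let $W(t)=\|x\psi(t)\|_{L^2}^2$ if $d=1$, and $W=0$ if $d=0$. In both cases $W\ge0$ and $W''=8K_x-4d\theta P$, by Lemma \ref{local}. Put $\sigma=1+v$ and $G=\cB+\frac\sigma8W'$. Proposition \ref{virial} gives
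\[
G'\le(\sigma+C_1\eps)K-\Big[\Big(1+\frac{d\sigma}2\Big)\theta-C_1\eps\Big]P+\mathcal E .
\]
Substitute $P=\frac{p+1}2K-(p+1)H$. At $\eps=0$ the coefficient of $K$ becomes $-\kappa$, where
\[
\kappa=\Big(1+\frac{d\sigma}2\Big)\frac{p-1}2-\sigma=\frac{p-1}2(1-\sigma\nu).
\]
This number is positive by \eqref{alpha}. We now fix $\eps\le\kappa/(8n)$ so small that
\begin{equation}\label{G}
G'\le-\frac\kappa2K+c_4H+\mathcal E
\end{equation}
with a constant $c_4>0$.

Multiply \eqref{G} by $(T-t)^n$ and integrate over $[0,T]$. On the left,
\[
\int_0^T(T-t)^nG'\,dt=-T^nG(0)+n\int_0^T(T-t)^{n-1}\Big(\cB+\frac\sigma8W'\Big)dt .
\]
Since $|\cB|\le2\eps(T-t)K$, the term with $\cB$ is at least $-\frac\kappa4\int_0^T(T-t)^nK\,dt$. Since $W\ge0$, one more integration by parts gives
\[
\int_0^T(T-t)^{n-1}W'\,dt\ge-T^{n-1}W(0).
\]
Also $|G(0)|\le2K(0)+\frac\sigma8|W'(0)|$. On the right, $n>\gamma$ implies
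\[
\int_0^T(T-t)^n\mathcal E\,dt\le C(M+M^{1+\gamma})(T^{n+1}+1).
\]
Collecting these bounds, we obtain \eqref{main} with $c_2=\kappa/4$ and $c_3=c_4/(n+1)$.
\end{proof}

\begin{remark}
If a solution as in Proposition \ref{apriori} has a finite maximal time $T_+$, letting $T\uparrow T_+$ gives $\int_0^{T_+}(T_+-t)^nK\,dt<\infty$. So the estimate also bounds the rate of blow-up from above.
\end{remark}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm1} and of Theorem \ref{thm3} (ii)]
If $H+\Lambda(M)<0$, the right side of \eqref{main} is negative for large $T$. Hence no solution exists on $[0,\infty)$. The symmetry $\psi(t)\mapsto\overline{\psi(-t)}$ gives the same conclusion on $(-\infty,0]$. For a solution on $[0,\infty)$,
\[
\frac1T\int_0^TK\,dt\le\frac1{T^{n+1}}\int_0^{2T}(2T-t)^nK\,dt ,
\]
so \eqref{avg} follows from \eqref{main} on $[0,2T]$.
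\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} (i)]
Let $\psi$ solve \eqref{HW} on $[0,\infty)\times\R$. Then so does $\lambda^{1/(p-1)}\psi(\lambda t,\lambda y)$. This scaling multiplies $K$ and $H$ by $\lambda^\nu$, and $M$ by $\lambda^{\nu-1}$. Applying \eqref{avg} to the rescaled solution, we get
\[
\limsup_{T\to\infty}\frac1T\int_0^TK\,dt\le C\big(H+\lambda^{-\nu}\Lambda(\lambda^{\nu-1}M)\big).
\]
The right side tends to $CH$ as $\lambda\to\infty$, which proves the second assertion.

If $H\le0$ and $M>0$, the Gagliardo--Nirenberg inequality gives $\frac{p+1}2K\le P\le CMK^{(p-1)/2}$. So $K$ is bounded below by a positive constant, which contradicts the bound just obtained. Time reversal finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}
Choose $T$ so that the right side of \eqref{main} is negative. Suppose that $\sup_{[0,T]}\|\psi_k\|_X$ stays bounded along a sequence $k\to\infty$. The space $X$ embeds in $L^{q}$ for some $q>p+1$; for $d=1$ one may take $q=6$. Hence, along that sequence,
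\[
e_k:=\sup_{0\le t\le T}\int_{\{|\psi_k|>k\}}|\psi_k|^{p+1}\le Ck^{p+1-q}\longrightarrow0 .
\]

We repeat Sections 2, 3 and 4.1 for $\psi_k$. The nonlinearity is still a real multiple of $\psi_k$, it satisfies $|f_k(z)|\le|z|^p$, and $f_k(\psi_k)\in L^\infty(0,T;X)$. Let $F_k(z)=\int_0^{|z|}f_k(s)\,ds$. Only three identities change:
\begin{itemize}
\item In the conserved energy, $|z|^{p+1}/(p+1)$ is replaced by $F_k(z)$.
\item In \eqref{pressure} and in the formula for $W''$, $\theta|z|^{p+1}$ is replaced by $\overline zf_k(z)-2F_k(z)$.
\end{itemize}
Each replacement is exact for $|z|\le k$, and changes the integrand by $O(|z|^{p+1})$ otherwise. Therefore \eqref{G} holds for $\psi_k$ with the additional term $Ce_k$. Then \eqref{main} holds with the additional term $Ce_kT^{n+1}$ and the same constant $C(\psi_0)$. Its right side is negative for large $k$, which is impossible. \qed

\section{Characterization of line solitons among global solutions}
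In this section $d=1$, $Y=\T$ and $q=2+2/\nu$. Since $p<5$, the one-dimensional solitons minimize the energy at fixed mass \cite{CL}, \cite[Chapter 8]{Caz}. Precisely, there is $E_p>0$ such that
\begin{equation}\label{1d}
\frac12\|g'\|_{L^2(\R)}^2-\frac1{p+1}\|g\|_{L^{p+1}(\R)}^{p+1}\ge-E_p\|g\|_{L^2(\R)}^q\qquad(g\in H^1(\R)).
\end{equation}
Equality holds for $g\ne0$ exactly when $g=e^{i\vartheta}R_\omega(\cdot-x_0)$ for some $\omega,\vartheta,x_0$.

For $u\in X$, put $r(y)=\|u(\cdot,y)\|_{L^2_x}$, and let $M$, $K_y$, $Z$ refer to $u$. The formula for the $\dot H^{1/2}$ norm in terms of differences shows that $\||D_y|^{1/2}r\|_{L^2}^2\le K_y$. Hence $\|r\|_{H^{1/2}}^2\le CZ$.

The following lemma is in the spirit of the small mass results of \cite{TTV} and \cite{BIK2}.

\begin{lemma}\label{well}
There is a constant $C_2$ such that every $u\in X$ satisfies
\begin{equation}\label{barrier}
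Z\le4\cH(u)+M+C_2MZ^{1/\nu}.
\end{equation}
If $M=\cM(R_\omega)$ is sufficiently small and $Z\le2M$, then
\begin{equation}\label{coercive}
\cH(u)\ge\cH(R_\omega)+\tfrac14K_y .
\end{equation}
\end{lemma}

\begin{proof}
The Gagliardo--Nirenberg and Young inequalities in $x$ give $\cH(u)\ge\frac14\cK(u)-C\int_\T r^q$. Moreover
\[
\int_\T r^q\le C\|r\|_{L^2}^2\|r\|_{H^{1/2}}^{q-2}\le CMZ^{1/\nu}.
\]
This proves \eqref{barrier}.

Let $\bar r=(M/2\pi)^{1/2}$, so that $\cH(R_\omega)=-2\pi E_p\bar r^q$. By \eqref{1d},
\[
\cH(u)-\cH(R_\omega)\ge\frac12K_y-E_p\int_\T(r^q-\bar r^q)\,dy .
\]
Expand $s\mapsto s^{q/2}$ at $s=\bar r^2$. The linear term integrates to zero, and so
\[
\int_\T(r^q-\bar r^q)\le C\int_\T(r+\bar r)^{q-2}(r-\bar r)^2\le C\|r\|_{H^{1/2}}^{q-2}\|r-\bar r\|_{L^4}^2 .
\]
Let $r_0$ be the mean of $r$. Then $0\le\bar r-r_0\le(\bar r^2-r_0^2)^{1/2}=(2\pi)^{-1/2}\|r-r_0\|_{L^2}$. The Sobolev and Poincar\'e inequalities now give $\|r-\bar r\|_{L^4}^2\le CK_y$. If $Z\le2M$, the integral is therefore at most $CM^{1/\nu}K_y$, and \eqref{coercive} follows for small $M$.
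\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $c_1$ so that $C_2MZ_*^{1/\nu-1}=1/2$. By \eqref{barrier},
\begin{equation}\label{gap}
Z\le Z_*\quad\Longrightarrow\quad Z\le8H+2M .
\end{equation}
As $\omega\to0$ we have $M\to0$ and $Z_*\to\infty$. We may thus take $c_0$ and $\omega_0$ so small that Lemma \ref{well} applies and that $H\le c_0Z_*$ implies
\[
8H+2M<Z_*,\qquad C\big(H+\Lambda(M)\big)<Z_*-M ,
\]
where $C$ is the constant in \eqref{avg}.

By \eqref{gap}, the continuous function $Z(t)$ never equals $Z_*$. If $Z(0)\le Z_*$, then \eqref{gap} gives the stated bound for all times of existence. If $Z(0)>Z_*$, then $K(t)>Z_*-M$ for all times of existence. By \eqref{avg} and time reversal, the solution is then global in neither direction. This proves (i).

Suppose now that $H\le\cH(R_\omega)<0$ and that blow-up does not occur. By (i), $Z(0)\le2M$. Then \eqref{coercive} forces $K_y(0)=0$ and $H=\cH(R_\omega)$. So $\psi_0$ does not depend on $y$ and gives equality in \eqref{1d}. It is a soliton, and its mass determines the frequency $\omega$. This proves (ii).
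\end{proof}

\appendix
\section{Local theory}
The facts below are standard. On the plane, the existence statement is essentially \cite[Theorem 1.6]{BIK1}. We indicate the proofs in our setting.

\begin{lemma}\label{local}
Let $0<\nu<1/3$.
\begin{itemize}
\item[(i)] Solutions in the sense of Definition \ref{def} are unique, satisfy $f(\psi)\in L^1_{\rm loc}(I;X)$, and conserve mass and energy. For real $\tilde\chi\in C_c^\infty(Y)$,
\[
\frac d{dt}\int\tilde\chi\rho\,dy=\int\cC_{\tilde\chi}\big(\psi(t,x,\cdot)\big)\,dx .
\]
If $d=1$ and $x\psi_0\in L^2$, then $W=\|x\psi\|_{L^2}^2$ is of class $C^2$ and $W''=8K_x-4\theta P$.
\item[(ii)] If $\psi_0\in X^s$ with $1/2<s\le1$, there is a maximal solution that is continuous in $X^s$. Its $X^s$ norm diverges at any finite endpoint of its lifespan.
\item[(iii)] With $f_k$ in place of $f$, every $\psi_0\in X$ generates a unique solution in $C(\R;X)$. The identities in (i) hold with the changes listed in Section 4.3.
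\end{itemize}
\end{lemma}

\begin{proof}
The chain rule and the description of $H^s$ by differences give, for $1/2\le s\le1$,
\begin{equation}\label{tame}
\|f(u)\|_{X^s}\le C\|u\|_{L^\infty}^{p-1}\|u\|_{X^s},\qquad \|f_k(u)\|_{X}\le C_k\|u\|_X .
\end{equation}

(i) Uniqueness follows from Gronwall's inequality in $L^2$, and $f(\psi)\in L^1_{\rm loc}(I;X)$ follows from \eqref{tame}. Let $A=-\partial_{xx}+|D_y|$. Then $e^{itA}\psi$ is absolutely continuous in $X$, and $\partial_t\psi\in L^1_{\rm loc}(I;X^*)$. This gives the two mass identities and $K'=2\langle A\psi,if(\psi)\rangle$. Mollifying in space gives $P'=(p+1)\langle\partial_t\psi,f(\psi)\rangle=\frac{p+1}2K'$, so the energy is conserved.

The operator $|D_y|$ commutes with $\partial_x$ and with functions of $x$. For smooth $a(x)$ with bounded derivatives we therefore have the usual identity
\[
\frac{d^2}{dt^2}\int a|\psi|^2=4\int a''|\partial_x\psi|^2-\int a''''|\psi|^2-2\theta\int a''|\psi|^{p+1}.
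\]
Taking $a=R^2a_0(x/R)$, with $a_0\in C_c^\infty$ nonnegative and equal to $x^2$ near $0$, and letting $R\to\infty$ gives the formula for $W''$, as in \cite[Section 6.5]{Caz}.

(ii) For $d=0$, use \eqref{tame} and $H^s\subset L^\infty$. For $d=1$, the group $e^{-it|D_y|}$ is unitary on $H^s_y$, and $e^{it\partial_{xx}}$ has a scalar kernel. The one-dimensional Strichartz estimate thus holds for $H^s_y$-valued functions:
\[
\|e^{-itA}u\|_{L^4_tL^\infty_{x,y}}\le C\|e^{-itA}u\|_{L^4_tL^\infty_xH^s_y}\le C\|u\|_{L^2_xH^s_y}.
\]
On a time interval of length $\tau$, \eqref{tame} gives
\[
\|f(\psi)\|_{L^1_tX^s}\le C\tau^{\frac{5-p}4}\|\psi\|_{L^4_tL^\infty}^{p-1}\|\psi\|_{L^\infty_tX^s}.
\]
So the Duhamel map is a contraction on a ball of $L^\infty_tX^s\cap L^4_tL^\infty$, equipped with the distance of $L^\infty_tL^2$. The time $\tau$ depends only on $\|\psi_0\|_{X^s}$.

(iii) The same contraction works on a ball of $L^\infty_tX$, with $\tau$ depending only on $k$. The proof of (i) applies with $f_k$ in place of $f$.
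\end{proof}

\end{document}
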